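\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}^2}}
\newcommand{\cs}{\,\sharp\,}

\begin{document}

\title[Dissolving rational blowdowns and surfaces with $p_g=0$]{On dissolving rational blowdowns and surfaces of general type with $p_g=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that one connected sum with $\CP$ turns rational blowdowns into ordinary blowdowns. More precisely, if a simply connected $4$-manifold $X$ is obtained from $Z$ by rationally blowing down any number of chains, with $\ell$ spheres in all, then $X\cs\CP\cs\ell\CPb$ is diffeomorphic to $Z\cs\CP$. Consequently, every simply connected complex surface which degenerates to a rational surface with quotient singularities has an almost completely decomposable blow-up. We also give a criterion for removing the blow-ups. We use it to obtain minimal surfaces of general type with $p_g=0$ and $K^2=1,2$ which are themselves almost completely decomposable, as the conjecture of Mandelbaum and Moishezon predicts.
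\end{abstract}

\maketitle

\section{Introduction}

Many small exotic $4$-manifolds come from the rational blowdown, an operation due to R.~Fintushel and R.~Stern~\cite{FS97} and generalized by J.~Park~\cite{Park97}. For coprime integers $p>q>0$, write
\[
\frac{p^2}{pq-1}=[c_1,\dots,c_\ell]=c_1-\cfrac{1}{c_2-\cdots},\qquad c_i\geq 2,
\]
and let $C_{p,q}$ be the linear plumbing of spheres of squares $-c_1,\dots,-c_\ell$. Its boundary is a lens space which also bounds a rational homology ball $B_{p,q}$. If a $4$-manifold $Z$ contains $C_{p,q}$, then
\[
X=(Z-\operatorname{int}C_{p,q})\cup B_{p,q}
\]
is called the \emph{rational blowdown} of $Z$. This is the topological effect of contracting a chain of rational curves and then taking a $\mathbb{Q}$-Gorenstein smoothing. Starting from rational surfaces, Y.~Lee and J.~Park~\cite{LP07} and H.~Park, J.~Park and D.~Shin~\cite{PPS3,PPS4} constructed in this way simply connected minimal surfaces of general type with $p_g=0$ and $1\le K^2\le 4$. These surfaces are exotic copies of $\CP\cs(9-K^2)\CPb$.

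By a theorem of C.T.C.~Wall~\cite{Wall}, homeomorphic simply connected closed $4$-manifolds become diffeomorphic after adding enough copies of $S^2\times S^2$. The theorem gives no bound on the number of copies. For knot surgeries and logarithmic transforms along tori with simply connected complement, a single stabilization is known to suffice; see R.~\.{I}.~Baykur and N.~Sunukjian~\cite{BS} and the references there. R.~Mandelbaum and B.~Moishezon found that a single $\CP$ often has the same effect on a complex surface. We say that a $4$-manifold \emph{dissolves} if it is a connected sum of copies of $\CP$ and $\CPb$, and that $X$ is \emph{almost completely decomposable} (ACD) if $X\cs\CP$ dissolves. They proved that complete intersections and simply connected elliptic surfaces are ACD, and they conjectured that every simply connected complex surface is ACD~\cite{MM76,MM80,Moi,Man}. More recently, H.~Choi, J.~Park and K.-H.~Yun~\cite{CPY} showed that the knot surgered elliptic surfaces $E(n)_K$ are ACD, and Baykur~\cite{Bay} gave a second proof. The paper~\cite{CPY} ends by asking whether the same holds for all simply connected Lefschetz fibrations over $S^2$.

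In this article we treat rational blowdowns and surfaces of general type with $p_g=0$. Our first result holds for any ambient manifold, any number of chains and any values of $p$ and $q$.

\begin{thm}\label{Thm-1}
Let $X$ be obtained from a closed oriented smooth $4$-manifold $Z$ by rationally blowing down disjoint configurations $C_{p_1,q_1},\dots,C_{p_m,q_m}$, and let $\ell$ be the total number of spheres in them. If $X$ is simply connected, then
\[
X\cs\CP\cs\ell\CPb\ \text{ is diffeomorphic to }\ Z\cs\CP .
\]
\end{thm}

\begin{rem}
The summand $\CP$ cannot be omitted. In the examples above $Z$ is rational and $X$ is of general type, so no blow-up of $X$ is diffeomorphic to $Z$~\cite{FQ}.
\end{rem}

It follows that the property of having an ACD birational model passes in both directions through a degeneration with quotient singularities.

\begin{cor}\label{Cor-1}
Let $X$ be a smooth simply connected surface which is the general fiber of a flat projective family over a disk. Suppose that the central fiber is a normal surface with only quotient singularities, and let $\widetilde W$ be its minimal resolution. Then some blow-up of $X$ is ACD if and only if some blow-up of $\widetilde W$ is ACD. This is the case whenever $\widetilde W$ is not of general type. In particular, each of the simply connected surfaces with $p_g=0$ constructed in \cite{LP07,PPS3,PPS4} has an ACD blow-up.
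\end{cor}

To reach the conjecture itself one has to cancel the blow-ups. We do this for the configuration $C_p=C_{p,1}$. It is a chain of spheres $u_0,u_1,\dots,u_{p-2}$ with $u_0^2=-(p+2)$ and $u_i^2=-2$ for $i\geq1$.

\begin{thm}\label{Thm-2}
Let $Z$ be a smooth rational surface containing a smoothly embedded copy of $C_p$ whose $(-2)$-spheres are complex curves. Let $X$ be the rational blowdown, and assume that $b_2(X)\geq3$.
\begin{itemize}
\item[(1)] If $X$ is simply connected, then $X\cs\CP\cs\CPb$ dissolves.
\item[(2)] If a further $(-2)$-curve in $Z$ meets $u_{p-2}$ transversely in one point and misses the other $u_i$, then $X\cs\CP$ dissolves.
\end{itemize}
\end{thm}

For example, (1) shows that one stabilization suffices for the exotic $\CP\cs7\CPb$ of~\cite{Park05}. Our main application of (2) is to complex surfaces.

\begin{thm}\label{Thm-3}
For $k=1,2$, there is a minimal complex surface $X$ of general type with $p_g=0$ and $K^2=k$ such that $X\cs\CP$ is diffeomorphic to $2\CP\cs(9-k)\CPb$.
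\end{thm}

As far as we know, no surface of general type with $p_g=0$ was previously known to be ACD.

\begin{rem}
We do not settle the conjecture of Mandelbaum and Moishezon in general, nor the question of~\cite{CPY}. Two devices used below are borrowed. One is to view a stabilization as surgery on a well-chosen circle, as in \cite{Moi,Gom,BS}. The other is to raise a framing from $-2$ to $-1$ by sliding over a $\CP$, as in~\cite{CPY}. The surfaces of Theorem~\ref{Thm-3} are built by the method of Lee and Park~\cite{LP07}, from configurations chosen to fit Theorem~\ref{Thm-2}.
\end{rem}

\section{Kirby diagrams of rational balls}\label{Section-2}

In this section we recall a handle decomposition of $B_{p,q}$ and find out what happens when its $1$-handle is traded for a $2$-handle. All diffeomorphisms preserve orientation, and we refer to~\cite{GS} for Kirby calculus. The symbol $[c_1,\dots,c_n]$ also denotes the linear plumbing with framings $-c_1,\dots,-c_n$, while $(m_1,\dots,m_n)$ denotes the one with framings $m_1,\dots,m_n$.

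\subsection{The ball $B_{p,q}$}

We use the following standard facts.

\begin{itemize}
\item[(B1)] Take a simple closed curve on a Heegaard torus of $S^1\times S^2$ which winds $p\geq2$ times around $S^1$. Attach a $2$-handle to $S^1\times B^3$ along it, with framing $-1$ relative to the torus. The manifolds obtained in this way are exactly the balls $B_{p,q}$, and $B_{p,q}=B_{p,p-q}$ is determined among them by its boundary. It is the Milnor fiber of the $\mathbb{Q}$-Gorenstein smoothing of the Wahl singularity $\frac1{p^2}(1,pq-1)$. See \cite{LM,Lis}.
\item[(B2)] Every self-diffeomorphism of $\partial B_{p,q}$ extends over $B_{p,q}$. Thus a rational blowdown does not depend on the gluing map \cite{FS97,Park97}.
\item[(B3)] Let $s_-$ be the negative section of the ruled surface $\mathbb{F}_{p-1}$, and let $s$ be a section of square $p+1$. These sections meet once, and $B_p=B_{p,1}$ is the complement of a regular neighborhood of $s\cup s_-$ \cite{FS97}.
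\end{itemize}

Write $p/q=[a_1,\dots,a_r]$ and $p/(p-q)=[b_1,\dots,b_s]$. Then
\begin{equation}\label{Eq-chain}
C_{p,q}=[a_1,\dots,a_{r-1},a_r+b_s,b_{s-1},\dots,b_1],
\end{equation}
so $C_{p,q}$ has $\ell=r+s-1$ spheres. Moreover, the chain
\begin{equation}\label{Eq-zero}
P=[a_1,\dots,a_r,1,b_s,\dots,b_1]
\end{equation}
blows down to a single sphere of square $0$, and one of $a_r,b_s$ equals $2$. These well-known statements follow by induction from the case $(p,q)=(2,1)$. Indeed, replacing $(p,q)$ by $(p+q,q)$ increases $a_1$ by one and puts a $2$ in front of $b_1$, and replacing $q$ by $p-q$ reverses both chains.

We will use the following handle slide twice.

\begin{itemize}
\item[(S)] Let $K$ be an unknot with framing $f=m\pm1$, and let $K'$ be a parallel copy of $K$ with linking number $m$ and framing $f'$. Subtracting $K$ from $K'$ turns $K'$ into a meridian of $K$ with framing $f+f'-2m$.
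\end{itemize}

\subsection{Surgery on the core circle}

We write $B'_{p,q}$ for a manifold obtained from $B_{p,q}$ by surgery on the circle $S^1\times\{0\}\subset S^1\times B^3$, with either framing. Thus $B'_{p,q}$ is $D^2\times S^2$ with one $2$-handle attached.

\begin{lem}\label{Lem-circle}
Suppose that the rational blowdown $X$ of $C_{p,q}\subset Z$ is simply connected. Then, for any gluing map, $(Z-\operatorname{int}C_{p,q})\cup B'_{p,q}$ is diffeomorphic to $X\cs R$, where $R$ is an $S^2$-bundle over $S^2$. If this manifold is not spin, it is diffeomorphic to $X\cs\CP\cs\CPb$.
\end{lem}

\begin{proof}
By (B2), the manifold is obtained from $X$ by surgery on a circle. The circle is null-homotopic, so it can be isotoped into a ball. This gives the first statement. If $X\cs R$ is not spin, then either $R=\CP\cs\CPb$, or $X$ is not spin. In the second case the two choices of $R$ give diffeomorphic manifolds~\cite[Section 5.2]{GS}.
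\end{proof}

\begin{prop}\label{Prop-local}
For a suitable framing of the core circle, $B'_{p,q}\cs(\ell-1)\CPb$ is diffeomorphic to $C_{p,q}\cs\CP$.
\end{prop}

\begin{proof}
Replacing $q$ by $p-q$ if necessary, we assume that $b_s=2$. In the chain \eqref{Eq-zero}, let $\alpha,E,\gamma,\beta$ be the spheres corresponding to $a_r,1,b_s,b_{s-1}$ respectively. If $s=1$, there is no sphere $\beta$, and it is to be ignored below. Plumb one more sphere $D$ of square $-1$ to $E$, and call the resulting tree plumbing $P^+$.

We first identify $P^+$. We have $P\cong(D^2\times S^2)\cs(r+s)\CPb$. The boundary of a linear plumbing carries a $T^2$-action whose principal orbits are Heegaard tori. A meridian of $E$ lies on such a torus, and the torus induces its $0$-framing. Hence the $2$-handle $D$ is attached to $\partial P=S^1\times S^2$ as in (B1). Blowing down $D$ changes $P^+$ into the chain $[a_1,\dots,a_r,0,b_s,\dots,b_1]$, whose boundary is $\partial C_{p,q}$ by \eqref{Eq-chain}. By (B1), attaching $D$ to $S^1\times B^3$ therefore gives $B_{p,q}$. Thus
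\[
P^+\cong B'_{p,q}\cs(r+s)\CPb ,
\]
where the summands $\CPb$ are those split off by blowing down the chain $P$.

Now keep $D$, and blow down $E$ and then $\gamma$. These are the first two blowdowns of $P$, so the result is $B'_{p,q}\cs(\ell-1)\CPb$. Regard the spheres as complex curves. After the first blowdown, $\alpha,\gamma,D$ pass through one point with distinct tangents. After the second, $\alpha,\beta,D$ pass through one point, where they have the local equations
\begin{equation}\label{Eq-germ}
D=\{y=0\},\qquad \alpha=\{y=x^2\},\qquad \beta=\{x=0\}.
\end{equation}
Their squares are
\[
D^2=1,\qquad \alpha^2=-a_r+2,\qquad \beta^2=-b_{s-1}+1 .
\]
So a Kirby diagram consists of the link of the singularity \eqref{Eq-germ} with these framings, together with the chains $[a_{r-1},\dots,a_1]$ and $[b_{s-2},\dots,b_1]$, which begin with small meridians of $\alpha$ and $\beta$.

In this diagram $D$ is a $(+1)$-framed unknot. The link $\alpha\cup\beta$ is the closed $3$-braid $x\in\{0,\pm\sqrt y\}$ with axis $D$. It is a right-handed half twist whose middle strand is $\beta$. Blow down $D$, splitting off a copy of $\CP$. This adds a left-handed full twist, so $\alpha\cup\beta$ becomes the closure of a left-handed half twist. That link is the mirror image of the link of the node $x(y-x^2)=0$, and hence it is a Hopf link. The new framings are
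\[
(-a_r+2)-4=-(a_r+b_s)\qquad\text{and}\qquad(-b_{s-1}+1)-1=-b_{s-1},
\]
and the small meridians are not affected. By \eqref{Eq-chain}, we have a diagram of $C_{p,q}$.
\end{proof}

When $q=1$, the manifold $B'_{p,q}$ is itself a plumbing.

\begin{lem}\label{Lem-Bp}
For a suitable framing of the core circle, $B'_{p,1}$ is diffeomorphic to the plumbing $(-(p+1),\,p-1)$.
\end{lem}

\begin{proof}
The diagram of $B_p$ given by (B1) consists of an unknot $K$ with framing $p-1$ and a dotted parallel copy $K'$ with linking number $p$; see also \cite[Section 8.5]{GS}. Surgery changes the dot to the framing $0$. Now apply (S).
\end{proof}

\subsection{An ordinary blowdown}

We also need a known situation in which a rational blowdown is an ordinary one; compare~\cite{Kho}. We include the short proof.

\begin{lem}\label{Lem-trivial}
Suppose that $C_p\subset Z$, and that a sphere $E\subset Z$ of square $-1$ meets $u_{p-2}$ transversely in one point and misses the other $u_i$. Then the rational blowdown of $C_p$ is diffeomorphic to the manifold obtained from $Z$ by blowing down $E,u_{p-2},\dots,u_1$ in this order.
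\end{lem}

\begin{proof}
Let $N$ be a regular neighborhood of $C_p\cup E$. The $p-1$ blowdowns turn $N$ into the disk bundle $V$ over $S^2$ with Euler number $-(p+1)$, and they identify $\partial N$ with $\partial V$. The region $N-\operatorname{int}C_p$ is the union of a collar of $\partial N$ and a neighborhood of the cocore of the $2$-handle $E$. The framed boundary of this cocore is a $0$-framed meridian of $E$. Each blowdown makes it a meridian of the next sphere and raises its framing by one. So in $\partial V$ it is a circle fiber, framed in such a way that the disk fiber has relative square $p-1$.

On the other hand, $V$ is the complement of a tubular neighborhood $\nu(s)$ of $s$ in $\mathbb{F}_{p-1}$. After an isotopy, $s_-\cap\nu(s)$ is a disk $\delta$ in a fiber of the ruling. By (B3) we have $B_p\subset V$, and $V-\operatorname{int}B_p$ is the union of a collar of $\partial V$ and a neighborhood of the disk $s_-\cap V$. The boundary of this disk is again a circle fiber. With respect to the framing induced by this disk, $\delta$ has relative square $s_-^2=-(p-1)$. The fiber of the ruling has square $0$, so the disk fiber of $V$ has relative square $p-1$.

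Thus $N-\operatorname{int}C_p$ and $V-\operatorname{int}B_p$ are diffeomorphic relative to $\partial N=\partial V$. By (B2), the rational blowdown of $N$ is diffeomorphic to $V$ relative to the boundary.
\end{proof}

\section{Proof of Theorem~\ref{Thm-1}}\label{Section-3}

First suppose that there is a single configuration $C_{p,q}$. Glue $B'_{p,q}$ to $Z-\operatorname{int}C_{p,q}$ by the boundary restriction of the diffeomorphism in Proposition~\ref{Prop-local}. By Lemma~\ref{Lem-circle} we get
\[
X\cs R\cs(\ell-1)\CPb\cong Z\cs\CP
\]
for an $S^2$-bundle $R$ over $S^2$. The right-hand side is not spin. Hence, as in the proof of Lemma~\ref{Lem-circle}, we may replace $R$ by $\CP\cs\CPb$. This proves the theorem for $m=1$.

In general, let $X_j$ be the result of rationally blowing down the first $j$ configurations, so that $X_0=Z$ and $X_m=X$. Put $B=B_{p_j,q_j}\subset X_j$. The plumbing $C_{p_j,q_j}$ is simply connected. By van Kampen's theorem, $\pi_1(X_{j-1})$ is therefore the quotient of $\pi_1(X_j)$ by the normal closure of the image of $\pi_1(B)$. So all the $X_j$ are simply connected. If the $j$-th configuration has $\ell_j$ spheres, the first case gives
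\[
X_j\cs\CP\cs\ell_j\CPb\cong X_{j-1}\cs\CP .
\]
Each step returns the summand $\CP$ needed for the next one. Applying this for $j=m,\dots,1$ finishes the proof. \hfill\qed

\begin{proof}[Proof of Corollary~\ref{Cor-1}]
Let $W$ be the central fiber. We use a theorem of Koll\'ar and Shepherd-Barron~\cite[Section 3]{KSB}, as refined by Behnke and Christophersen~\cite{BC}. After a finite base change, every one-parameter smoothing of a quotient surface singularity is the blowdown of a $\mathbb{Q}$-Gorenstein smoothing of a partial resolution having only Wahl singularities, and the general fibers are the same. Apply this at each singular point of $W$. It shows that $X$ is diffeomorphic to a rational blowdown of some resolution $Z$ of $W$ along disjoint configurations $C_{p_i,q_i}$. Since $Z$ is a blow-up of $\widetilde W$, Theorem~\ref{Thm-1} gives
\[
X\cs\CP\cs\ell\CPb\cong\widetilde W\cs\CP\cs n\CPb
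\]
for some $\ell,n\ge0$. A blow-up of an ACD manifold is ACD, so the first assertion follows.

We also see that $\widetilde W$ is simply connected. If it is not of general type, then it is rational, or it is diffeomorphic to a simply connected elliptic surface, possibly blown up. All of these are ACD~\cite{Moi}. Finally, the surfaces of \cite{LP07,PPS3,PPS4} are by construction smoothings of rational surfaces with quotient singularities.
\end{proof}

\section{Proof of Theorem~\ref{Thm-2}}\label{Section-4}

The idea is to describe the stabilized manifold in a way that involves only the $(-2)$-spheres. The sphere $u_0$ may be embedded in a very complicated way, but a chain of $(-2)$-curves in a rational surface is easy to understand.

Let $A=u_1\cup\dots\cup u_n$, $n\ge 1$, be a chain of $(-2)$-spheres in a $4$-manifold $Z$. In $Z\cs\CP$, slide $u_n$ over a line $H\subset\CP$. The result is a sphere $u_n'$ of square $-1$ which meets $H$ once, so we get the chain
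\begin{equation}\label{Eq-slide}
u_1,\dots,u_{n-1},u_n',H\qquad\text{with framings}\qquad(-2,\dots,-2,-1,+1).
\end{equation}
Let $M(Z,A)$ be the manifold obtained by blowing down $u_n',u_{n-1},\dots,u_1$. It depends only on the diffeomorphism type of $Z$ together with the ordered chain $A$.

\begin{lem}\label{Lem-M}
Suppose that a sphere $e\subset Z$ of square $-1$ meets $A$ transversely in a single point, lying on $u_1$ or on $u_n$. Let $Z'$ be obtained by blowing down $e$ and all of $A$. Then $M(Z,A)\cong Z'\cs R$ for an $S^2$-bundle $R$ over $S^2$.
\end{lem}

\begin{proof}
A neighborhood of $A\cup e$ is bounded by $S^3$, and its complement is a punctured copy of $Z'$. It suffices to show that the operation turns this neighborhood into the plumbing $(0,n+1)$, which is a punctured $S^2$-bundle over $S^2$.

If $e$ meets $u_1$, this is immediate from \eqref{Eq-slide}. If $e$ meets $u_n$, then $e$ and $H$ are two parallel meridians of $u_n'$ in the Kirby diagram. After the $n$ blowdowns they are parallel copies of an unknot, with linking number $n$ and framings $n-1$ and $n+1$. By (S) we again get $(0,n+1)$.
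\end{proof}

\begin{lem}\label{Lem-standard}
Let $A=u_1\cup\dots\cup u_n$ be a chain of $(-2)$-curves in a smooth rational surface $Z$ with $b_2(Z)\geq n+3$. Suppose that some class $u_0\in H_2(Z;\mathbb{Z})$ satisfies $u_0\cdot u_1=\pm1$ and $u_0\cdot u_i=0$ for $i>1$. Then $(Z,A)$ is diffeomorphic to a pair consisting of a rational surface and a chain of $(-2)$-curves which some $(-1)$-curve meets transversely in a single point, lying on an end component.
\end{lem}

\begin{proof}
Call a $(-1)$-curve as in the statement \emph{good}. Contract $(-1)$-curves disjoint from $A$ as long as possible, say $j$ times, and let $Z_*$ be the result. The diffeomorphism type of $(Z,A)$ is recovered by blowing up any $j$ points of $Z_*-A$. So we may assume that $Z_*$ contains no good curve.

Contract $A\subset Z_*$ to a rational double point. The canonical class of the resulting surface is not nef, so there is a $K$-negative extremal contraction~\cite[Theorem 3.7]{KM}. Suppose that it is birational. The contracted curve then lifts to a curve $e\subset Z_*$ with $K\cdot e<0$ such that $A\cup e$ is negative definite. So $e$ is a $(-1)$-curve, and it meets $A$ by the choice of $Z_*$. If $e\cdot\sum u_i\geq2$, then $(e+u_i+\dots+u_{i'})^2>0$ for suitable $i\le i'$. If $e$ meets $u_i$ with $1<i<n$, then $(u_{i-1}+2u_i+u_{i+1}+2e)^2\geq0$. Hence $e$ is good, contrary to our assumption. Two cases remain.

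\medskip
\noindent\emph{Case 1: the contraction is onto a curve.}
Then $b_2(Z_*)=n+2$, so $j\geq1$. The surface $Z_*$ is ruled, and its only singular fiber consists of $A$ and one more curve $e$. Since $K$ has degree $-2$ on a fiber, $e$ is a $(-1)$-curve of multiplicity $2$. The multiplicities $m_i$ of the $u_i$ satisfy
\[
2m_i=m_{i-1}+m_{i+1}+2\,e\cdot u_i,\qquad m_0=m_{n+1}=0 .
\]
If $m_i=1$ for some $1<i<n$, these equations force $m_1=\dots=m_n=1$, which contradicts the equation for $i=1$. Hence any section $\sigma$ meets $A$ transversely in a single point of an end component.

Blow up a point of a smooth fiber and contract the proper transform of that fiber. This changes $\sigma^2$ by $-1$ or $+1$, according as the point does or does not lie on $\sigma$. It does not change the diffeomorphism type of the pair $(Z_*\cs\CPb,A)$. Repeating it, we arrange that $\sigma^2=-1$, and then $\sigma$ is good. Since $j\geq1$, we recover $(Z,A)$ by blowing up $j$ points outside $A\cup\sigma$.

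\medskip
\noindent\emph{Case 2: the contraction is onto a point.}
Then $b_2(Z_*)=n+1$, so $j\geq2$. The image of $u_0$ in $H_2(Z_*;\mathbb{Z})$ has the same intersection numbers with the $u_i$. It therefore maps to a generator of the discriminant group $\mathbb{Z}/(n+1)$ of the lattice spanned by $A$. So this lattice is primitive, and its orthogonal complement is generated by a class of square $n+1$. The canonical class lies in this complement and has square $9-n>0$. Thus $9-n=d^2(n+1)$ for an integer $d$, which gives $n=1$ or $n=4$.

If $n=1$, then $Z_*=\mathbb{F}_2$ and $A$ is a section of the ruling. If $n=4$, take any $(-1)$-curve $e\subset Z_*$. As $K^2=5$ and $K\cdot e=-1$, the orthogonal projection of $e$ to the span of $A$ has square $-6/5$. The numbers $e\cdot u_i$ are non-negative, and the inverse of the Cartan matrix of $A_4$ has positive entries, with diagonal $\frac45,\frac65,\frac65,\frac45$. Hence $e$ meets $A$ exactly once, on $u_2$ or $u_3$. Say it is $u_2$. Then $u_1+2u_2+u_3+2e$ is a fiber of a ruling for which $u_4$ is a section.

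For both values of $n$, a general fiber meets $A$ transversely in a single point of an end component. Blowing up another point of this fiber gives a good curve.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm-2}]
Note that $b_2(Z)=b_2(X)+p-1\geq p+2$.

(1) For $p=2$ this is Theorem~\ref{Thm-1}. For $p\geq3$, let $A=u_1\cup\dots\cup u_{p-2}$. The operation defining $M(Z,A)$ takes place inside $C_p\cs\CP$, and it turns this manifold into the plumbing $(-(p+1),p-1)$. By Lemmas~\ref{Lem-Bp} and~\ref{Lem-circle}, we have $M(Z,A)\cong X\cs R$ for an $S^2$-bundle $R$ over $S^2$.

On the other hand, Lemmas~\ref{Lem-standard} and~\ref{Lem-M} show that $M(Z,A)$ is the connected sum of an $S^2$-bundle over $S^2$ and a rational surface $Z'$ with $b_2(Z')=b_2(X)\geq3$. Such a manifold is not spin, and it dissolves. By Lemma~\ref{Lem-circle} it is diffeomorphic to $X\cs\CP\cs\CPb$.

(2) Let $u_{p-1}$ be the additional curve, and let $A=u_1\cup\dots\cup u_{p-1}$. The manifold $X\cs\CP$ is the rational blowdown of $C_p\subset Z\cs\CP$. Sliding $u_{p-1}$ over a line, away from $C_p$, gives a sphere of square $-1$ which satisfies the hypothesis of Lemma~\ref{Lem-trivial}. Hence
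\[
X\cs\CP\cong M(Z,A).
\]
By Lemmas~\ref{Lem-standard} and~\ref{Lem-M}, this is the connected sum of a rational surface and an $S^2$-bundle over $S^2$. It is not spin, so it dissolves.
\end{proof}

\section{Examples}\label{Section-5}

In this section we prove Theorem~\ref{Thm-3}. Each surface is the rational blowdown of a rational surface along two chains, one of which is a copy of $C_p$ with an additional $(-2)$-curve. We first smooth the other chain, and then apply Theorem~\ref{Thm-2} to the intermediate surface. The next lemma ensures that this intermediate surface is rational. It is a simple instance of the bounds on Wahl singularities studied by J.~Rana and G.~Urz\'ua~\cite{RU}.

For a chain $C=C_{p,q}$ of $\ell$ rational curves in a surface $Z$, let $\Delta_C$ be the $\mathbb{Q}$-divisor supported on $C$ such that $K_Z+\Delta_C$ is orthogonal to the curves of $C$. It is effective, and $(K_Z+\Delta_C)^2=K_Z^2+\ell$. For $C_p$ we have
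\[
\Delta_{C_p}=\sum_{i=0}^{p-2}\frac{p-1-i}{p}\,u_i .
\]

\begin{lem}\label{Lem-rational}
Let $Z$ be a simply connected smooth projective surface with $p_g=0$ which contains $C_p$ as a chain of rational curves. Suppose that $L=K_Z+\Delta_{C_p}$ is nef and that $L^2=k>0$. If $p\geq 2k+2$, then $Z$ is rational.
\end{lem}

\begin{proof}
Suppose not. Then $Z$ has a minimal model with nef canonical class. Write $K_Z=K_0+E_1+\dots+E_m$, where $K_0$ is the pullback of that class and the $E_i$ are the total transforms of the exceptional curves. Since $K_Z^2=k-(p-1)$, we have
\begin{equation}\label{Eq-m}
m=K_0^2+p-1-k .
\end{equation}
If a $(-2)$-curve $u$ is not contracted in the minimal model, then all terms of $0=K_0\cdot u+\sum E_i\cdot u$ are non-negative. So $K_0\cdot u=0$, and $u$ misses the exceptional locus. The chain $u_1,\dots,u_{p-2}$ is nonempty and connected. Hence it is either entirely contracted or disjoint from the exceptional locus.

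Suppose that it is contracted. At least one $(-1)$-curve is contracted as well, so $m\geq p-1$, and $K_0^2\geq k$ by \eqref{Eq-m}. The divisor $L-K_0$ is effective and nonzero, while $L$ and $K_0$ are nef. Thus $k=L^2\geq L\cdot K_0\geq K_0^2\geq k$. It follows that $L\cdot(L-K_0)=(L-K_0)^2=0$. By the Hodge index theorem $L-K_0$ is numerically trivial, which is absurd.

Suppose that it is disjoint from the exceptional locus. Then $u_0$ is not contracted. From $0\le L\cdot E_i=-1+\frac{p-1}{p}\,u_0\cdot E_i$ we get $u_0\cdot E_i\geq2$. Therefore $p=K_Z\cdot u_0\geq K_0\cdot u_0+2m$, and \eqref{Eq-m} gives
\[
K_0\cdot u_0+2K_0^2\le 2k+2-p\le0 .
\]
So $K_0\cdot u_0=K_0^2=0$, and hence $L\cdot K_0=0$. By the Hodge index theorem $K_0$ is numerically trivial. As $Z$ is simply connected, its minimal model is a $K3$ surface. This contradicts $p_g=0$.
\end{proof}

\subsection{A rational elliptic surface}

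Consider the pencil of plane cubics spanned by
\[
xyz\qquad\text{and}\qquad(x+z)\big((y+z)(x+y)+2z^2\big).
\]
The second cubic consists of a line $G'$ and a smooth conic $G$. They meet in two points, which are not base points. Blowing up the nine base points gives an elliptic surface $Y\to\mathbb{CP}^1$. We label the total transforms of the exceptional curves as follows.
\begin{itemize}
\item $e_1,e_2$ lie over $[0:1:0]$, the second point being the direction of $G'$.
\item $e_3,e_4$ lie over $[1:0:0]$, the second point being the direction of $G$.
\item $e_5,e_6$ lie over the two points of $G\cap\{x=0\}$.
\item $e_7,e_8,e_9$ lie over $[-1:0:1]$, $[-2:0:1]$ and $[1:-1:0]$ respectively.
\end{itemize}
Let $h$ be the class of a line. The cubic $xyz$ gives a fiber of type $I_5$ whose components, in cyclic order, are
\begin{gather*}
\Theta_0=h-e_1-e_5-e_6,\qquad \Theta_1=e_1-e_2,\qquad \Theta_2=h-e_1-e_3-e_9,\\
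\Theta_3=e_3-e_4,\qquad \Theta_4=h-e_3-e_7-e_8 .
\end{gather*}
The second cubic gives a fiber of type $I_2$ with components
\[
G=2h-e_3-e_4-e_5-e_6-e_8-e_9,\qquad G'=h-e_1-e_2-e_7 .
\]

\begin{lem}\label{Lem-fibers}
The remaining singular fibers of $Y$ are five irreducible nodal curves.
\end{lem}

\begin{proof}
On $(\mathbb{C}^*)^2$ the fibration is given by $\varphi=(x+1)\big((y+1)(x+y)+2\big)/(xy)$. Its critical points with $x\neq-1$ are the solutions of
\[
x=y^2-2,\qquad (y+1)x^2=y^2+y+2 .
\]
They correspond to the roots of $g(y)=y^5+y^4-4y^3-5y^2+3y+2$. Modulo $3$, the polynomial $g$ has no root. Its remainders on division by the three irreducible monic quadratics $y^2+1$, $y^2+y+2$, $y^2+2y+2$ are $2y+2$, $2y$, $y+1$. Hence $g$ is irreducible over $\mathbb{Q}$. So there are five such critical points, and their critical values $(y+1)(x+1)^2/y$ are nonzero.

Since $Y$ has Euler characteristic $12=5+2+5$, these five points are nodes of their fibers, and they account for all the remaining singularities of fibers. The five critical values are Galois conjugate and $5$ is prime, so they are all distinct or all equal. In the second case $Y$ would have fibers $I_5,I_5,I_2$. This is impossible, because $4+4+1>b_2(Y)-2$.
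\end{proof}

Put
\[
S_1=e_2,\qquad S_2=e_5,\qquad S_3=e_6,\qquad S_4=2h-e_3-e_4-e_6-e_7-e_9 .
\]
Among the components of reducible fibers, $S_1$ has intersection number $1$ with $\Theta_1$ and $G'$; the classes $S_2$ and $S_3$ have intersection number $1$ with $\Theta_0$ and $G$; and $S_4$ has intersection number $1$ with $\Theta_0$ and $G'$. All other intersection numbers with these components are zero. Also $S_3\cdot S_4=1$, and $S_i\cdot S_j=0$ for the other pairs $i<j$.

The first three classes are sections, and so is $S_4$. Indeed, $S_4^2=K_Y\cdot S_4=-1$, so $S_4$ is effective by Riemann--Roch. Write $S_4=\sigma+V$, with $\sigma$ a section and $V$ an effective vertical divisor. Then $0=S_4^2-\sigma^2=S_4\cdot V+\sigma\cdot V$, and both terms are non-negative. Hence $\sigma\cdot V=V^2=0$, which forces $V=0$.

By Lemma~\ref{Lem-fibers} we can choose two nodal fibers $F_1,F_2$ which miss the point $S_3\cap S_4$. Let $Y'$ be the blow-up of $Y$ at their nodes, with exceptional curves $N_1,N_2$. We denote proper transforms by the same letters, so that $F_i^2=-4$ on $Y'$. The divisor
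\[
\Gamma=F_1+F_2+G+\Theta_1+\dots+\Theta_4+S_1+\dots+S_4+N_1+N_2
\]
has simple normal crossings on $Y'$.

\subsection{The two configurations}

For $k=1,2$ we construct a surface $Z$ from $Y'$. In both cases we first blow up the three points
\[
F_1\cap S_3,\qquad F_1\cap S_4,\qquad F_2\cap S_1 .
\]
We call $T$ the exceptional curve over the first point, and we blow up $F_1\cap T$.

\medskip
\noindent\textbf{$K^2=1$ case:}
We also blow up $S_3\cap S_4$. Then $K_Z^2=-7$, and $Z$ contains the following disjoint chains $C=C_5$ and $C'=C_{8,5}$. The last row gives the coefficients of $\Delta_C$ and $\Delta_{C'}$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc|cccc}
\text{curve}&F_1&S_1&\Theta_1&\Theta_2&T&S_3&F_2&S_4\\ \hline
\text{square}&-7&-2&-2&-2&-2&-3&-5&-3\\
\text{coefficient}&\frac45&\frac35&\frac25&\frac15&\frac38&\frac68&\frac78&\frac58
\end{array}
\]
We put $D=\Theta_3$.

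\medskip
\noindent\textbf{$K^2=2$ case:}
Instead of $S_3\cap S_4$, we blow up $F_1\cap S_2$, $F_2\cap S_3$ and $G\cap S_3$. Then $K_Z^2=-9$, and $Z$ contains the following disjoint chains $C=C_6$ and $C'=C_{17,10}$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc|cccccc}
\text{curve}&F_1&S_1&\Theta_1&\Theta_2&\Theta_3&T&S_3&S_4&F_2&S_2&G\\ \hline
\text{square}&-8&-2&-2&-2&-2&-2&-4&-2&-6&-2&-3\\
\text{coefficient}&\frac56&\frac46&\frac36&\frac26&\frac16&\frac7{17}&\frac{14}{17}&\frac{15}{17}&\frac{16}{17}&\frac{13}{17}&\frac{10}{17}
\end{array}
\]
We put $D=\Theta_4$.

\medskip

In both cases $C=C_p$ with $p\geq2k+2$. The $(-2)$-curve $D$ meets the last curve of $C$ once, and it misses the rest of $C\cup C'$. Let $W$ be the projective surface obtained by contracting $C$ and $C'$, and let $W^+$ be the one obtained by contracting $C\cup D$ and $C'$. Each has two cyclic quotient singularities.

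\begin{lem}\label{Lem-nef}
The canonical divisor $K_W$ is nef, and $K_W^2=k$.
\end{lem}

\begin{proof}
The pullback of $K_W$ is $L=K_Z+\Delta_C+\Delta_{C'}$. Its square is $-7+8=1$ in the first case and $-9+11=2$ in the second.

On $Y'$ we have $K_{Y'}\equiv-\frac12(F_1+F_2)$, and $F_1+F_2$ is smooth. So on $Z$ the class $K_Z+\frac12(F_1+F_2)$ is represented by an effective $\mathbb{Q}$-divisor which is exceptional over $Y'$. Both $F_i$ have coefficient greater than $\frac12$ in the tables. Hence $L$ is numerically equivalent to an effective $\mathbb{Q}$-divisor supported on $C\cup C'$ and the exceptional $(-1)$-curves of $Z\to Y'$. It suffices to check that $L$ is non-negative on these curves.

It vanishes on the curves of $C\cup C'$. An exceptional $(-1)$-curve joins two curves of $C\cup C'$, and the degree of $L$ on it is the sum of their coefficients minus $1$. One of them joins $F_1$ to $T$, and we have $\frac45+\frac38>1$ and $\frac56+\frac7{17}>1$. Each of the others joins two curves whose coefficients both exceed $\frac12$.
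\end{proof}

The next lemma follows the argument of Lee and Park~\cite{LP07}.

\begin{lem}\label{Lem-obstruction}
We have $H^2(W,T_W)=0$ and $H^2(W^+,T_{W^+})=0$.
\end{lem}

\begin{proof}
Let $\Lambda=F_2+G+\Theta_1+\dots+\Theta_4$. On $Y'$ we have $K_{Y'}\sim-F_1-N_1+N_2$. By Serre duality, $H^2(Y',T_{Y'}(-\log(F_1+\Lambda)))$ is dual to
\[
H^0\big(Y',\Omega^1_{Y'}(\log(F_1+\Lambda))(-F_1-N_1+N_2)\big)\subset H^0\big(Y',\Omega^1_{Y'}(\log\Lambda)(N_2)\big).
\]
An element of the last space defines a section of the locally free sheaf $\Omega^1_Y(\log\Lambda)$ outside two points of $Y$, and hence on all of $Y$. The components of $\Lambda$ are linearly independent in $H^2(Y;\mathbb{C})$, so its residues vanish. Since $H^0(Y,\Omega^1_Y)=0$, the element is zero.

Suppose that a smooth curve $S$ is added to a divisor $\Gamma_0$, and that the sum has simple normal crossings. There is an exact sequence
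\[
0\longrightarrow T(-\log(\Gamma_0+S))\longrightarrow T(-\log\Gamma_0)\longrightarrow\mathcal{N}_S\longrightarrow0 .
\]
It shows that the vanishing of $H^2$ is preserved when we delete any component, and also when we add a $(-1)$-curve. Thus $H^2(Y',T_{Y'}(-\log\Gamma))=0$. The vanishing is also preserved when we blow up a node and take the reduced total transform, since the new logarithmic tangent sheaf is the pullback of the old one. All the blow-ups in $Z\to Y'$ are of this kind. Hence $H^2(Z,T_Z(-\log E))=0$ both for $E=C\cup C'$ and for $E=C\cup D\cup C'$.

Let $\pi$ be the contraction of $E$. Near each chain $\pi$ is toric. There $T_Z(-\log E)$ contains the trivial bundle of vector fields tangent to the full toric boundary, and the quotient is supported on two curves on which $\pi$ is finite. Since $R^1\pi_*\mathcal{O}_Z=0$, we get $R^1\pi_*T_Z(-\log E)=0$. The Leray spectral sequence now gives $H^2(\pi_*T_Z(-\log E))=0$. The natural map from this sheaf to the tangent sheaf of the contracted surface is an isomorphism outside two points, so it induces an isomorphism on $H^2$.
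\end{proof}

\subsection{Proof of Theorem~\ref{Thm-3}}

By Lemma~\ref{Lem-obstruction}, any collection of local deformations of the singular points of $W$ or of $W^+$ is induced by a global deformation \cite{Wahl,LP07}. Both surfaces have $H^2(\mathcal{O})=0$, so these deformations are projective over a small disk. In such a family, a $\mathbb{Q}$-Cartier divisor which is nef on one fiber is nef on a very general fiber~\cite[Section 1.4]{Laz}.

Let $X$ be a very general fiber of a $\mathbb{Q}$-Gorenstein smoothing of $W$. By Lemma~\ref{Lem-nef}, $K_X$ is nef and $K_X^2=k$, so $X$ is a minimal surface of general type. As a smooth manifold, $X$ is the rational blowdown of $Z$ along $C$ and $C'$. In particular $b_2^+(X)=1$ and $b_2(X)=10-k$, and so $p_g(X)=0$.

Next, deform $W^+$ so that the deformation is locally trivial at the image of $C\cup D$ and is a $\mathbb{Q}$-Gorenstein smoothing at the image of $C'$. Resolve the first singularity in all fibers at once. The central fiber becomes $Z$ with $C'$ contracted. A general fiber $Z_t$ is a smooth projective surface which contains $C\cup D$ as a chain of rational curves. It is diffeomorphic to the rational blowdown of $Z$ along $C'$, by a diffeomorphism matching the two copies of $C\cup D$. Therefore $X$ is diffeomorphic to the rational blowdown of $C=C_p\subset Z_t$.

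We claim that $Z_t$ is rational. The group $\pi_1(\partial C')$ is generated by a meridian of the end curve $T$. This meridian bounds a disk outside $C'$, contained in the $(-1)$-curve which joins $T$ to $F_1$. Hence $Z-C'$ is simply connected. The fundamental group of a ball $B_{p,q}$ is generated by loops in its boundary, so $Z_t$ is simply connected too. Also $b_2^+(Z_t)=1$, so $p_g(Z_t)=0$. The divisor $K_{Z_t}+\Delta_C$ specializes to the pullback of $K_W$ on the central fiber. So it is nef of square $k$ for very general $t$. Since $p\geq2k+2$, Lemma~\ref{Lem-rational} proves the claim.

Now Theorem~\ref{Thm-2}(2) applies to $C\cup D\subset Z_t$, and it shows that $X\cs\CP$ dissolves. Comparing Betti numbers, we get $X\cs\CP\cong2\CP\cs(9-k)\CPb$. \hfill\qed

\begin{rem}
Combining Theorem~\ref{Thm-1} with~\cite{CPY}, we see that every simply connected $4$-manifold obtained from some $E(n)_K$ by blow-ups and rational blowdowns has an ACD blow-up. If such a manifold is symplectic, then each Lefschetz pencil on it with enough base points gives an ACD Lefschetz fibration over $S^2$. For the surfaces of Theorem~\ref{Thm-3} this holds for every Lefschetz pencil.
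\end{rem}

\begin{rem}
We do not know whether the blow-ups in Corollary~\ref{Cor-1} can always be removed, for instance for the surfaces with $K^2=3,4$ of \cite{PPS3,PPS4}. The proof of Proposition~\ref{Prop-local} exhibits the exceptional spheres explicitly. What is missing is an analogue of Lemma~\ref{Lem-standard} for chains which contain spheres of square less than $-2$.
\end{rem}

\end{document}
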